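\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Problem}[Theorem]{Problem}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\def\card{\mathrm{card}}
\numberwithin{equation}{section}

\title{Hyperfiniteness and partitions of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We apply Lipschitz partitions of unity to the question whether Borel graphs of subexponential growth are hyperfinite. A positive answer was known for polynomial growth (Bernshteyn-Yu) and for growth $\exp(r^\gamma)$ with $\gamma$ up to about $0.15$ (Greb\'{\i}k-Marks-Rozho\v{n}-Shinko). Our main result gives a positive answer for every $\gamma<\frac12$, and even for growth $\exp(O(\sqrt r/\log^2 r))$. It applies to increasing unions of graphs with exponents below $\frac12$ as well. The question remains open for $\gamma\ge\frac12$.
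\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\textbf{Hyperfiniteness} (see \ref{HyperfiniteDef}) is the property of a Borel equivalence relation of being an increasing union of Borel equivalence relations with finite classes. B.Weiss \cite{We} asked if all Borel actions of countable amenable groups have hyperfinite orbit relations. That is so for groups of polynomial growth \cite{JKL}, abelian groups \cite{GJ}, locally nilpotent groups \cite{SS}, and polycyclic groups \cite{CJMST}. The last of those papers introduced \textbf{Borel asymptotic dimension} and tied the subject to coarse geometry.

The simplest geometric reason for amenability is slow growth of balls. Growth makes sense without a group, and one is led to the following well-known question (see \cite{BY} and \cite{GMRS}):

\begin{Problem}\label{MainProblem}
Suppose $G$ is a Borel graph of subexponential growth (see \ref{GrowthDef}). Is $G$ hyperfinite?
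\end{Problem}

Two cases of \ref{MainProblem} have been solved.

\begin{Theorem}[Bernshteyn-Yu \cite{BY}]\label{BYThm}
Borel graphs of polynomial growth are hyperfinite.
\end{Theorem}

\begin{Theorem}[Greb\'{\i}k-Marks-Rozho\v{n}-Shinko \cite{GMRS}]\label{GMRSThm}
There is $\gamma>0$ such that Borel graphs of growth $\exp(O(r^\gamma))$ are hyperfinite.
\end{Theorem}

The exponent announced by the authors of \ref{GMRSThm} is approximately $0.15$, and we are not aware of a better one. Our main result, Theorem \ref{MainResult}, has the following consequence:

\begin{Theorem}\label{IntroThm}
Borel graphs of growth $\exp(O(\sqrt r/\log^2r))$ are hyperfinite. In particular, \ref{GMRSThm} holds for every $\gamma<\frac12$.
\end{Theorem}

In fact, such a graph has an infinite sequence of uniformly bounded Borel partitions with the property that each edge is cut by at most $K$ of them, $K$ being a constant. We also treat growth bounds that depend on the center of the ball (see \ref{PointwiseCor}) and increasing unions (see \ref{UnionCor}). We do not solve \ref{MainProblem} in full. Remark \ref{LimitRemark} shows where the method stops.

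We take the language of Lipschitz partitions of unity from J.Dydak's paper \cite{Dy} on \textbf{countable asymptotic dimension}. There, a Lipschitz partition of unity is extended over each member of an $R$-disjoint family separately. The extensions fit together because the Lipschitz condition is automatic at distances above $R$. Each step worsens the Lipschitz constant by a known amount, and the scales are chosen in advance to pay for that (see Lemmas 2.9, 4.1, 7.4 and Theorem 7.6 in \cite{Dy}).

In steps that resemble that scheme, we push partitions of unity all the way to the $0$-skeleton. One step doubles the Lipschitz constant and shrinks the set on which the partition of unity misses the vertices. The difficulty is that infinitely many partitions of unity have to be treated and those sets must not pile up at any point. Our contribution is to select, on each member of the $R$-disjoint family, the extension that is cheapest for a given weight. A pasting formula with no loss in the Lipschitz constant (see \ref{PastingLemma}) shows that this one choice is good when viewed from all points of the space simultaneously (see \ref{HalvingThm}).

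Other ingredients are borrowed as well. Proving hyperfiniteness by keeping boundaries from different scales apart goes back to Gao and Jackson \cite{GJ}. The route from volume growth through covers by few $R$-disjoint families to hyperfiniteness is that of \cite{GMRS}. The counting in Section 3 is modeled on Papasoglu's argument in \cite{Pa}, and the convergence proof there uses a device of Conley and Tamuz \cite{CT}. The weights in Section 6 are an instance of the multiplicative weights method (see \cite{AHK}). The proofs do not use \ref{BYThm} or \ref{GMRSThm}.

\section{Basic concepts}

This section fixes our terminology. Logarithms are natural and radii are non-negative integers.

\begin{Definition}
A \textbf{Borel metric space} is a non-empty standard Borel space $X$ with a Borel metric $d:X\times X\to\{0,1,2,\ldots,\infty\}$ whose balls $B(x,r)=\{y\mid d(x,y)\leq r\}$ are finite. $E_d$ denotes the equivalence relation $d(x,y)<\infty$.
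\end{Definition}

The main example is a locally finite Borel graph with its path metric. Real valued metrics can be rounded up, so nothing is lost by allowing integer values only.

\begin{Definition}\label{HyperfiniteDef}
A Borel equivalence relation is \textbf{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. A Borel graph is hyperfinite if its connectedness relation is.
\end{Definition}

\begin{Definition}
A family of subsets of $X$ is \textbf{uniformly bounded} if the diameters of its members have a common finite bound. It is $R$-\textbf{disjoint} if points of different members are at distance greater than $R$.

The $R$-\textbf{components} of $A\subset X$ are the classes of the equivalence relation on $A$ generated by the condition $d(x,y)\leq R$. They form an $R$-disjoint family. We say $A$ is $R$-\textbf{small} if that family is uniformly bounded.
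\end{Definition}

\begin{Definition}\label{GrowthDef}
The \textbf{growth} of $X$ is the function $V(r)=\sup\limits_{x\in X}\card(B(x,r))$. For $\delta>0$ put
$$H(\delta)=\log\sum_{r=0}^\infty V(r)\cdot e^{-\delta r}.$$
$X$ is of \textbf{subexponential growth} if $H(\delta)<\infty$ for all $\delta>0$.
\end{Definition}

Notice $H(\delta)>0$ and, with the convention $e^{-\infty}=0$,
\begin{equation}\label{HBounds}
V(r)\leq e^{H(\delta)+\delta r},\qquad \sum_{z\in X}e^{-\delta d(x,z)}\leq e^{H(\delta)}
\end{equation}
for all $r$ and all $x\in X$.

\begin{Lemma}\label{GrowthLemma}
Suppose $V(r)\leq\exp(C\sqrt r/\log^2r)$ for all $r\ge2$. There is a constant $C'$ such that
$$H(\delta)\leq\frac{C'}{\delta\cdot\log^4(1/\delta)}\quad\text{for all }0<\delta\leq\tfrac12.$$
\end{Lemma}
\begin{proof}
Put $L=\log(1/\delta)$. If $r\leq1/\delta$, then $\log V(r)\leq\log V(\max(r,2))\leq C\delta^{-1/2}/\log^22$. If $r>1/\delta$, then
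$$\log V(r)-\frac{\delta r}2\leq\frac{C\sqrt r}{L^2}-\frac{\delta r}2\leq\frac{C^2}{2\delta L^4}.$$
Since $\sum_{r\ge0}e^{-\delta r/2}\leq4/\delta$, we get
$$H(\delta)\leq\frac{C\delta^{-1/2}}{\log^22}+\frac{C^2}{2\delta L^4}+\log\frac4\delta.$$
On $(0,\frac12]$ each of the three terms is at most a constant multiple of $1/(\delta L^4)$.
\end{proof}

We need three standard facts from descriptive set theory.
\begin{itemize}
\item[F1.] A Borel subset of $X\times X$ with countable sections is a countable union of graphs of Borel partial functions (Lusin-Novikov, Theorem 18.10 in \cite{Ke}).
\item[F2.] A Borel graph of bounded degree has a proper Borel coloring with finitely many colors (Proposition 4.6 in \cite{KST}).
\item[F3.] If $E$ is a Borel equivalence relation with countable classes, $A$ is a Borel set meeting each class, and $E|A$ is hyperfinite, then $E$ is hyperfinite (Proposition 5.2 in \cite{DJK}).
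\end{itemize}
Fix a Borel linear order on $X$. By F1, balls and finite $R$-components of Borel sets can be listed in that order in a Borel way. Therefore a rule which inspects Borel data on such sets and selects the first of finitely many options defines a Borel function. All our choices are of that kind.

\section{Growth and $R$-disjointness}

In this section we cover $X$ by few Borel $R$-small sets. Those covers are the source of our partitions of unity.

\begin{Lemma}\label{CarvingLemma}
Suppose $X$ is a Borel metric space of subexponential growth, $Y\subset X$ is Borel, and $s\ge0$, $R\ge1$ are integers. There is a Borel $R$-small set $A\subset Y$ such that
$$2\cdot\card((Y\setminus A)\cap B(x,s))\leq\card(Y\cap B(x,s+R))$$
for all $x\in X$.
\end{Lemma}
\begin{proof}
Put $\rho=s+R$. It suffices to find a Borel $R$-small set $A\subset Y$ satisfying
\begin{equation}\label{Stable}
\card(Y\cap B(x,s))\leq\card(A\cap B(x,\rho))
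\end{equation}
for all $x\in X$. Indeed, $\card((Y\setminus A)\cap B(x,s))$ is then bounded by both $\card(A\cap B(x,\rho))$ and $\card((Y\setminus A)\cap B(x,\rho))$, and we add the two bounds.

By F2, $X$ is the union of finitely many Borel sets in each of which distinct points are more than $2\rho$ apart. Repeat those sets cyclically to get a sequence $X_0,X_1,\ldots$. Put $A_0=\emptyset$. Given $A_t$, say $x\in X_t$ \textbf{moves} at time $t$ if \eqref{Stable} fails for $x$ and $A_t$. Obtain $A_{t+1}$ from $A_t$ by replacing $A_t\cap B(x,\rho)$ with $Y\cap B(x,s)$ for each $x$ that moves at time $t$. The balls $B(x,\rho)$, $x\in X_t$, are mutually disjoint, so $A_{t+1}$ is a well-defined Borel subset of $Y$.

Each inserted set $Y\cap B(x,s)$ is more than $R$ away from the rest of $A_{t+1}$, and points of $A_{t+1}$ outside of the inserted sets belong to $A_t$. By induction, all $R$-components of all $A_t$ are of diameter at most $2s$.

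\textbf{Claim}: Each point moves only finitely many times.\\
\textbf{Proof of Claim}: Pick $\delta>0$ so small that $e^{-\delta\rho}-V(\rho)\cdot(e^{\delta\rho}-e^{-\delta\rho})\ge\frac12$. Fix $y\in X$ and consider $\Phi_t=\sum_{z\in A_t}e^{-\delta d(y,z)}$. By \eqref{HBounds}, $0\leq\Phi_t\leq e^{H(\delta)}$. A move of $x$ removes $a\leq V(\rho)$ points of $B(x,\rho)$ and inserts at least $a+1$ points of that ball. Its contribution to $\Phi_{t+1}-\Phi_t$ is at least
$$e^{-\delta d(y,x)}\cdot\big((a+1)e^{-\delta\rho}-ae^{\delta\rho}\big)\ge\tfrac12e^{-\delta d(y,x)}.$$
Thus $\Phi_t$ never decreases, and it increases by at least $\frac12$ whenever $y$ moves. That proves the Claim.

Balls being finite, the sets $A_t$ are eventually constant on each ball. Let $A$ be their pointwise limit. It is Borel. Each finite subset of $A$ is contained in some $A_t$, so $R$-components of $A$ are of diameter at most $2s$. If \eqref{Stable} failed for $A$ and some $x$, then $x$ would move at all sufficiently large times $t$ with $x\in X_t$, contrary to the Claim.
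\end{proof}

\begin{Proposition}\label{CoverProp}
Suppose $X$ is a Borel metric space of subexponential growth. If $N,R\ge1$ are integers and $V(N\cdot R)<2^N$, then $X$ is the union of $N$ Borel $R$-small sets.
\end{Proposition}
\begin{proof}
Put $Y_0=X$. For $1\leq k\leq N$ apply \ref{CarvingLemma} to $Y_{k-1}$ and $s=(N-k)\cdot R$ to get $A_k$, and put $Y_k=Y_{k-1}\setminus A_k$. For every $x\in X$ the resulting $N$ inequalities combine to
$$2^N\cdot\card(Y_N\cap B(x,0))\leq\card(B(x,N\cdot R))<2^N.$$
Hence $Y_N=\emptyset$.
\end{proof}

\begin{Corollary}\label{CoverCor}
For each integer $R\ge1$, a Borel metric space of subexponential growth is the union of $\lceil6\cdot H(\frac1{2R})\rceil$ Borel $R$-small sets.
\end{Corollary}
\begin{proof}
Let $N$ be that number. By \eqref{HBounds}, $\log V(N\cdot R)\leq\frac N6+\frac N2<N\cdot\log2$.
\end{proof}

\section{Pasting cut-off functions}

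The partitions of unity we need are of a special kind, and each of them is encoded by one integer valued function.

\begin{Definition}\label{CutoffDef}
Let $w\ge1$ be an integer. A \textbf{cut-off function of width} $w$ on $X$ is a Borel $1$-Lipschitz function $f:X\to\{0,1,\ldots,w\}$ such that the set $\{f>0\}$ is $w$-small. Its \textbf{transition set} is
$$Z(f)=\{x\in X\mid0<f(x)<w\}.$$
The width is regarded as a part of the data, and we use the notation $Z(f)$ for arbitrary functions $f:X\to\{0,\ldots,w\}$.
\end{Definition}

\begin{Remark}
Let $S$ consist of the $w$-components of $\{f>0\}$ and one extra vertex $\ast$. Assign to $x$ the weight $f(x)/w$ at its component and the remaining weight at $\ast$. In the notation of \cite{Dy} that is a $(\frac2w,0)$-Lipschitz partition of unity $X\to\Delta(S)^{(1)}$, and preimages of stars of the vertices other than $\ast$ are uniformly bounded. $Z(f)$ is the set of points not sent to the $0$-skeleton.
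\end{Remark}

\begin{Definition}
A cut-off function $g$ of width $v$ \textbf{sharpens} a cut-off function $f$ of width $w\ge v$ if $g(x)=0$ whenever $f(x)=0$, and $g(x)=v$ whenever $f(x)=w$.
\end{Definition}

Sharpening is transitive and it implies $Z(g)\subset Z(f)$. Cut-off functions of width $1$ are characteristic functions of sets.

The next lemma is an analog of Lemma 4.1 of \cite{Dy}. Convex combinations used there increase the Lipschitz constant. We need the pasted function to belong to the same class as the given ones, so we use maxima and minima.

\begin{Lemma}\label{PastingLemma}
Suppose $g,h:X\to\{0,\ldots,w\}$ are $1$-Lipschitz, $x\in X$, and $s\ge0$ is an integer. There is a $1$-Lipschitz function $p:X\to\{0,\ldots,w\}$ such that
\begin{itemize}
\item[a.] $p=h$ on $B(x,s)$,
\item[b.] $p=g$ outside of $B(x,s+w)$,
\item[c.] $p(z)=g(z)$ whenever $g(z)=h(z)$.
\end{itemize}
\end{Lemma}
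\begin{proof}
Put $u(z)=\min(w,\max(0,s+w-d(x,z)))$. That function is $1$-Lipschitz, equals $w$ on $B(x,s)$, and vanishes outside of $B(x,s+w)$. Define
$$p=\max\big(\min(h,u),\ \min(g,w-u),\ \min(g,h)\big).$$
Maxima and minima of $1$-Lipschitz functions are $1$-Lipschitz. If $u(z)=w$, then the three entries are $h(z)$, $0$, and a number not exceeding $h(z)$, which gives a). If $u(z)=0$, they are $0$, $g(z)$, and a number not exceeding $g(z)$, which gives b). If $g(z)=h(z)$, then the third entry equals $g(z)$ and is the largest, which gives c).
\end{proof}

\section{Halving the width}

A cut-off function $f$ of width $2w$ has two obvious sharpenings of width $w$, namely $\min(f,w)$ and $\max(f-w,0)$. Their transition sets are disjoint, so one of them carries at most half of any given finite measure on $Z(f)$. Which one does depends on the measure. The following result provides a single sharpening that does nearly as well for a whole family of measures, one centered at each point of $X$.

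\begin{Theorem}\label{HalvingThm}
Suppose $X$ is a Borel metric space of subexponential growth, $f$ is a cut-off function of width $2w$, and $\omega:X\to(0,\infty)$ is a bounded Borel function. There is a cut-off function $g$ of width $w$ which sharpens $f$ and satisfies
$$\sum_{z\in Z(g)}\omega(z)\cdot e^{-\delta d(x,z)}\leq\Big(e^{\delta w}-\frac12\Big)\cdot\sum_{z\in Z(f)}\omega(z)\cdot e^{-\delta d(x,z)}$$
for all $x\in X$ and all $\delta>0$.
\end{Theorem}
\begin{proof}
For a finite set $F$ write $\omega(F)=\sum_{z\in F}\omega(z)$. Call $g:X\to\{0,\ldots,w\}$ \textbf{admissible} if it is $1$-Lipschitz and equals $f/2$ on $X\setminus Z(f)$. In that case $Z(g)\subset Z(f)$ and $\{g>0\}\subset\{f>0\}$. In particular, every Borel admissible function is a cut-off function of width $w$ sharpening $f$. The functions
$$h_0=\min(f,w),\qquad h_1=\max(f-w,0)$$
are admissible, and the sets $Z(h_0)=\{0<f<w\}$, $Z(h_1)=\{w<f<2w\}$ are disjoint.

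Each $w$-component $U$ of $Z(f)$ is finite. Let $\mathcal G_U$ be the set of functions $U\to\{0,\ldots,w\}$ whose union with $(f/2)|(X\setminus Z(f))$ is $1$-Lipschitz. It is finite and contains $h_0|U$. For functions with values in $\{0,\ldots,w\}$ the Lipschitz inequality is automatic at distances greater than $w$. That has two consequences. First, $\mathcal G_U$ is determined by $d$ and $f$ on the $w$-neighborhood of $U$. Second, a function equal to $f/2$ on $X\setminus Z(f)$ is admissible if and only if its restriction to each $U$ belongs to $\mathcal G_U$.

Define $g$ to be $f/2$ on $X\setminus Z(f)$. On each $U$ let $g$ be the lexicographically first element of $\mathcal G_U$ minimizing $\omega(U\cap Z(g))$. Then $g$ is Borel and admissible. If $p$ is admissible and agrees with $g$ outside of a finite set $F$, then
\begin{equation}\label{Minimal}
\omega(Z(g)\cap F)\leq\omega(Z(p)\cap F).
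\end{equation}
To see that, add the inequalities $\omega(U\cap Z(g))\leq\omega(U\cap Z(p))$ over the components $U$ meeting $F$ and cancel the terms coming from points outside of $F$.

Fix $x\in X$ and put
$$\mu(s)=\omega(Z(f)\cap B(x,s)),\qquad\nu(s)=\omega(Z(g)\cap B(x,s)).$$
Given $s\ge0$ and $i\in\{0,1\}$, apply \ref{PastingLemma} to $g$ and $h_i$. The resulting function $p$ is admissible by c) of \ref{PastingLemma}. It equals $h_i$ on $B(x,s)$ and it equals $g$ outside of $F=B(x,s+w)$. Since $Z(p)\subset Z(f)$, \eqref{Minimal} yields
$$\nu(s)\leq\omega(Z(p)\cap F)\leq\omega(Z(h_i)\cap B(x,s))+\mu(s+w)-\mu(s).$$
Averaging over $i=0,1$ we obtain
\begin{equation}\label{BallIneq}
\nu(s)\leq\mu(s+w)-\tfrac12\mu(s).
\end{equation}

Let $q=e^{-\delta}$. As $\sum_{s\ge r}(1-q)q^s=q^r$, we have
$$\sum_{s\ge0}(1-q)q^s\mu(s)=\sum_{z\in Z(f)}\omega(z)\cdot q^{d(x,z)},$$
and the same identity holds for $\nu$ and $Z(g)$. Those sums are finite by \eqref{HBounds}. Also,
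$$\sum_{s\ge0}(1-q)q^s\mu(s+w)\leq q^{-w}\cdot\sum_{s\ge0}(1-q)q^s\mu(s).$$
Multiply \eqref{BallIneq} by $(1-q)q^s$ and add over $s\ge0$ to complete the proof.
\end{proof}

\section{Sharpening infinitely many cut-off functions}

In this section we sharpen a sequence of cut-off functions to width $1$, one function at a time. The weight used in \ref{HalvingThm} will be large at points which stayed in transition sets more than their share of times in the past.

We say a set $A$ \textbf{separates} $x$ and $y$ if it contains exactly one of them.

\begin{Theorem}\label{SharpeningThm}
Let $X$ be a Borel metric space of subexponential growth. Assume that
\begin{itemize}
\item[a.] $f^1,f^2,\ldots$ are cut-off functions on $X$ and $f^n$ is of width $2^{j(n)}$,
\item[b.] for each $j\ge0$ there are at most $N_j<\infty$ indices $n$ with $j(n)=j$,
\item[c.] $0<\epsilon_j\leq1$ for $j\ge0$ and $\sum\epsilon_j<\infty$,
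\item[d.] with $\delta_j=2^{-j}\log(1+\epsilon_j)$, the sum
$$T=\sum_{j=0}^\infty2^{-j}\Big(N_j+\frac{2H(\delta_j)}{\epsilon_j}\Big)$$
is finite.
\end{itemize}
There are a constant $M$ and Borel sets $A^n$, $n\ge1$, such that
\begin{itemize}
\item[1.] $\{f^n=2^{j(n)}\}\subset A^n\subset\{f^n>0\}$ for all $n$,
\item[2.] if $d(x,y)<2^j$, then at most $M\cdot2^j$ indices $n$ with $j(n)\ge j$ have the property that $A^n$ separates $x$ and $y$.
\end{itemize}
\end{Theorem}
\begin{proof}
Put $a_j=1+\epsilon_j$ and $b_j=1+\epsilon_j\cdot(\frac12+\epsilon_j)$. By induction on $n$ we define cut-off functions $f^n_j$ of width $2^j$ for $0\leq j\leq j(n)$, and bounded Borel functions $\omega^n_j:X\to(0,\infty)$ for all $j\ge0$. We abbreviate $Z(f^n_j)$ to $Z^n_j$.

Start with $\omega^0_j=1$ for all $j$. Suppose all $\omega^{n-1}_j$ are known. Put $f^n_{j(n)}=f^n$. For $j=j(n)-1,\ldots,0$ let $f^n_j$ be the result of applying \ref{HalvingThm} to $f^n_{j+1}$ and the weight $\omega^{n-1}_j$. Then $Z^n_j\subset Z^n_{j+1}$ and we define
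$$\omega^n_j(z)=\begin{cases}
\omega^{n-1}_j(z)\cdot a_j/b_j&\text{if }z\in Z^n_j,\\
\omega^{n-1}_j(z)/b_j&\text{if }z\in Z^n_{j+1}\setminus Z^n_j,\\
\omega^{n-1}_j(z)&\text{if }z\notin Z^n_{j+1}.
\end{cases}$$
For $j\ge j(n)$ put $\omega^n_j=\omega^{n-1}_j$. Finally, let $A^n=\{f^n_0=1\}$. Since $f^n_0$ sharpens $f^n$, Condition 1 holds.

\textbf{Claim 1}: $\omega^n_j(x)\leq e^{H(\delta_j)}$ for all $n$, $j$, and $x$.\\
\textbf{Proof of Claim 1}: Fix $j$ and $x$. For $Y\subset X$ put
$$\Phi^n(Y)=\sum_{z\in Y}\omega^n_j(z)\cdot e^{-\delta_jd(x,z)}.$$
Suppose $j<j(n)$. As $e^{\delta_j2^j}=1+\epsilon_j$, Theorem \ref{HalvingThm} says that $\Phi^{n-1}(Z^n_j)\leq(\frac12+\epsilon_j)\cdot\Phi^{n-1}(Z^n_{j+1})$. Therefore
$$\Phi^n(Z^n_{j+1})=\frac{\Phi^{n-1}(Z^n_{j+1})+\epsilon_j\cdot\Phi^{n-1}(Z^n_j)}{b_j}\leq\Phi^{n-1}(Z^n_{j+1}).$$
The weight does not change outside of $Z^n_{j+1}$, so $\Phi^n(X)\leq\Phi^{n-1}(X)$. The same is true if $j\ge j(n)$, as then the weight does not change at all. Using \eqref{HBounds} we get $\omega^n_j(x)\leq\Phi^n(X)\leq\Phi^0(X)\leq e^{H(\delta_j)}$, and Claim 1 is proved.

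Let $\lambda_j=(1+\epsilon_j)(1+2\epsilon_j)$ and $\Lambda=\prod_{j\ge0}\lambda_j$. By c), $\Lambda$ is finite.

\textbf{Claim 2}: For all $j\ge0$ and $x\in X$ there are at most $\Lambda\cdot T\cdot2^j$ indices $n$ such that $j(n)\ge j$ and $x\in Z^n_j$.\\
\textbf{Proof of Claim 2}: Fix $x$ and $m\ge1$. Let $k_j$ be the number of $n\leq m$ such that $j(n)\ge j$ and $x\in Z^n_j$. Let $u_j$ be the number of those among them for which $j(n)>j$. By b), $k_j\leq N_j+u_j$. The definition of the weights gives
$$\omega^m_j(x)=a_j^{u_j}\cdot b_j^{-k_{j+1}},$$
so $u_j\cdot\log a_j\leq k_{j+1}\cdot\log b_j+H(\delta_j)$ by Claim 1. Since $\log a_j\ge\frac{\epsilon_j}{1+\epsilon_j}$, $\log b_j\leq\epsilon_j\cdot(\frac12+\epsilon_j)$, and $\epsilon_j\leq1$, that implies
$$u_j\leq\frac{\lambda_j}2\cdot k_{j+1}+\frac{2H(\delta_j)}{\epsilon_j}.$$
Consequently,
$$\frac{k_j}{2^j}\leq\lambda_j\cdot\frac{k_{j+1}}{2^{j+1}}+2^{-j}\Big(N_j+\frac{2H(\delta_j)}{\epsilon_j}\Big).$$
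We have $k_i=0$ as soon as $i>j(n)$ for all $n\leq m$. Iterating the last inequality from such an $i$ down to $j$ results in $k_j\leq\Lambda\cdot T\cdot2^j$. That bound does not depend on $m$, and Claim 2 is proved.

Suppose $d(x,y)<2^j$, $j(n)\ge j$, and neither $x$ nor $y$ belongs to $Z^n_j$. The numbers $f^n_j(x)$ and $f^n_j(y)$ lie in $\{0,2^j\}$ and differ by less than $2^j$, so they are equal. As $f^n_0$ sharpens $f^n_j$, the set $A^n$ does not separate $x$ and $y$. By Claim 2, Condition 2 holds with $M=2\Lambda\cdot T$.
\end{proof}

\section{Hyperfiniteness}

We are ready to apply \ref{SharpeningThm} to cut-off functions arising from the covers of Section 3.

\begin{Theorem}\label{MainResult}
Let $X$ be a Borel metric space such that $V(r)\leq\exp(C\sqrt r/\log^2r)$ for some $C$ and all $r\ge2$. There are a constant $K$ and Borel equivalence relations $F_j$, $j\ge0$, on $X$ with the following properties:
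\begin{itemize}
\item[1.] for each $j$ the family of classes of $F_j$ is uniformly bounded,
\item[2.] $\card(\{j\mid(x,y)\notin F_j\})\leq K\cdot d(x,y)$ whenever $d(x,y)<\infty$.
\end{itemize}
In particular, $E_d$ is hyperfinite.
\end{Theorem}
\begin{proof}
By \ref{GrowthLemma}, $X$ is of subexponential growth. Constants implicit in the $O$-notation below do not depend on $j$.

Given $j\ge0$, apply \ref{CoverCor} with $R=3\cdot2^j$ to cover $X$ by $N_j$ Borel $R$-small sets. According to \ref{GrowthLemma},
$$N_j=O\big(2^j\cdot(j+2)^{-4}\big).$$
For each set $D$ of that cover consider
$$f(x)=\max(0,2^j-d(x,D)),$$
where the distance to the empty set is $\infty$. That function is Borel and $1$-Lipschitz. To each point of $\{f>0\}$ assign a nearest point of $D$. Points at distance at most $2^j$ are assigned points at distance at most $R$, so each $2^j$-component of $\{f>0\}$ lies in the $2^j$-neighborhood of one $R$-component of $D$. Thus $f$ is a cut-off function of width $2^j$, and $f=2^j$ on $D$. List the functions obtained for all $j$ and $D$ as $f^1,f^2,\ldots$, with $f^n$ of width $2^{j(n)}$.

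Put $\epsilon_j=(j+2)^{-4/3}$ and $\delta_j=2^{-j}\log(1+\epsilon_j)$. Since $\epsilon_j\leq\frac12$, we have $\epsilon_j\cdot2^{-j-1}\leq\delta_j\leq2^{-j-1}$. By \ref{GrowthLemma}, $H(\delta_j)=O\big(2^j\cdot\epsilon_j^{-1}\cdot(j+2)^{-4}\big)$. Hence
$$2^{-j}\Big(N_j+\frac{2H(\delta_j)}{\epsilon_j}\Big)=O\big(\epsilon_j^{-2}\cdot(j+2)^{-4}\big)=O\big((j+2)^{-4/3}\big),$$
and all assumptions of \ref{SharpeningThm} are satisfied. Let $M$ and $A^n$ be as in its conclusion. By Condition 1 there, for each $j$ the sets $A^n$ with $j(n)=j$ form a finite cover of $X$ by $2^j$-small sets.

Let $n_j(x)$ be the least $n$ such that $j(n)=j$ and $x\in A^n$. Declare $(x,y)\in F_j$ if $n_j(x)=n_j(y)$ and the points $x,y$ lie in the same $2^j$-component of $A^{n_j(x)}$. That is a Borel equivalence relation whose classes are uniformly bounded.

Suppose $0<d(x,y)<\infty$ and pick $i\ge1$ satisfying $2^{i-1}\leq d(x,y)<2^i$. If $j\ge i$ and no $A^n$ with $j(n)=j$ separates $x$ and $y$, then $(x,y)\in F_j$. By Condition 2 of \ref{SharpeningThm},
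$$\card(\{j\mid(x,y)\notin F_j\})\leq i+M\cdot2^i\leq(1+2M)\cdot d(x,y),$$
so $K=1+2M$ works.

Finally, put $E_m=\bigcap_{j\ge m}F_j$. Those are Borel equivalence relations and they increase with $m$. By 1), each $E_m$ is contained in $E_d$ and has finite classes. By 2), their union is $E_d$.
\end{proof}

Theorem \ref{IntroThm} is the case of a path metric. Since \ref{MainResult} allows other metrics as well, the growth bound need not be uniform and the degree need not be bounded.

\begin{Corollary}\label{PointwiseCor}
Suppose $G$ is a locally finite Borel graph on $X$. If
$$\limsup_{r\to\infty}\frac{\log^2r}{\sqrt r}\cdot\log\card(B(x,r))<\infty$$
for each $x\in X$, then $G$ is hyperfinite.
\end{Corollary}
\begin{proof}
Let $d$ be the path metric of $G$. For an integer $C\ge1$ let $X_C$ be the set of $x$ such that $\card(B(x,r))\leq\exp(C\sqrt r/\log^2r)$ for all $r\ge2$. Those Borel sets increase and cover $X$. Theorem \ref{MainResult} applies to each non-empty $X_C$ with the metric restricted from $X$, so $E_d|X_C$ is hyperfinite. Let $Y_C$ be the union of the components of $G$ meeting $X_C$, and let $Y_0=\emptyset$. The set $Y_C$ is Borel by F1 and $E_d|Y_C$ is hyperfinite by F3. The sets $Y_C\setminus Y_{C-1}$ form a countable partition of $X$ into invariant Borel sets on which $E_d$ is hyperfinite. Hence $E_d$ is hyperfinite.
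\end{proof}

\begin{Corollary}\label{UnionCor}
Suppose $G_1\subset G_2\subset\ldots$ are Borel graphs on $X$ and each $G_k$ is of growth $\exp(O(r^{\gamma_k}))$ for some $\gamma_k<\frac12$. Then $\bigcup_kG_k$ is hyperfinite.
\end{Corollary}
\begin{proof}
Choose integers $2\leq L_1<L_2<\ldots$ such that, for $r\ge L_k$, all $r$-balls of $G_k$ have at most $\exp(\sqrt r/\log^2r)$ points. Give an edge the length $L_k$, where $k$ is the least index such that the edge belongs to $G_k$. The resulting path metric $d$ is Borel by F1, and $E_d$ is the connectedness relation of $\bigcup_kG_k$. If $r<L_1$, then $r$-balls of $d$ are singletons. If $L_k\leq r<L_{k+1}$, then they are contained in $r$-balls of $G_k$. Thus \ref{MainResult} applies with $C=1$.
\end{proof}

\begin{Corollary}\label{GroupCor}
Suppose $\Gamma$ is a countable group and each finitely generated subgroup of $\Gamma$ is of growth $\exp(O(r^\gamma))$ for some $\gamma<\frac12$ depending on the subgroup. Then the orbit relation of every Borel action of $\Gamma$ is hyperfinite.
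\end{Corollary}
\begin{proof}
Enumerate $\Gamma$, let $G_k$ be the Schreier graph of the action with respect to the first $k$ elements, and use \ref{UnionCor}.
\end{proof}

\begin{Remark}
Corollary \ref{GroupCor} contains the hyperfiniteness theorems of \cite{GJ} and \cite{SS}. Grigorchuk's Gap Conjecture (see \cite{Gr}) predicts that all groups in \ref{GroupCor} are locally virtually nilpotent, and our proof is independent of that conjecture. Graphs, unlike groups, are known to attain all the intermediate exponents, and it is for graphs that \ref{MainResult} covers new examples.
\end{Remark}

\begin{Remark}\label{LimitRemark}
Sections 3 to 5 are valid for all spaces of subexponential growth. The exponent $\frac12$ enters only through assumption d) of \ref{SharpeningThm}. If $\log V(r)$ is of order $r^\gamma$, then $H(\delta)$ is of order $\delta^{-\gamma/(1-\gamma)}$, so the terms of $T$ do not converge to $0$ once $\gamma\ge\frac12$. Problem \ref{MainProblem} therefore remains open for $\frac12\leq\gamma<1$ and for faster subexponential growth. In particular, our results do not apply to free actions of the first Grigorchuk group, whose growth exponent is approximately $0.767$ (see \cite{EZ}).
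\end{Remark}

\begin{thebibliography}{99}

\bibitem{AHK} S. Arora, E. Hazan, S. Kale, \emph{The multiplicative weights update method: a meta-algorithm and applications}, Theory Comput. 8 (2012), 121--164.

\bibitem{BY} A. Bernshteyn, J. Yu, \emph{Large-scale geometry of Borel graphs of polynomial growth}, arXiv:2302.04727.

\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023), 3175--3226.

\bibitem{CT} C. Conley, O. Tamuz, \emph{Unfriendly colorings of graphs with finite average degree}, Proc. London Math. Soc.

\bibitem{DJK} R. Dougherty, S. Jackson, A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994), 193--225.

\bibitem{Dy} J. Dydak, \emph{Coarse amenability and discreteness}, J. Aust. Math. Soc. 100 (2016), 65--77. Statement numbers refer to the arXiv version.

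\bibitem{EZ} A. Erschler, T. Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. 219 (2020), 1069--1155.

\bibitem{GJ} S. Gao, S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. 201 (2015), 309--383.

\bibitem{GMRS} J. Greb\'{\i}k, A. S. Marks, V. Rozho\v{n}, F. Shinko, \emph{Borel dimension growth and hyperfiniteness}, arXiv:2608.22565.

\bibitem{Gr} R. Grigorchuk, \emph{On the gap conjecture concerning group growth}, Bull. Math. Sci. 4 (2014), 113--128.

\bibitem{JKL} S. Jackson, A. S. Kechris, A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002), 1--80.

\bibitem{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{KST} A. S. Kechris, S. Solecki, S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. 141 (1999), 1--44.

\bibitem{Pa} P. Papasoglu, \emph{Polynomial growth and asymptotic dimension}, Israel J. Math. 255 (2023).

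\bibitem{SS} S. Schneider, B. Seward, \emph{Locally nilpotent groups and hyperfinite equivalence relations}, Math. Res. Lett. 31 (2024).

\bibitem{We} B. Weiss, \emph{Measurable dynamics}, Contemp. Math. 26 (1984), 395--421.

\end{thebibliography}

\end{document}
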